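# Measure rigidity for random holomorphic dynamical systems on the Riemann sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study random compositions of finitely many rational maps of degree two or more, chosen independently or by a Markov rule. Suppose that the compositions do not all have the same measure of maximal entropy. We prove that every ergodic stationary measure with positive Lyapunov exponent is finitely supported, or absolutely continuous on an invariant real algebraic curve, or equivalent to area. Nothing is assumed about entropy, critical orbits or separation. We deduce an analogue of Furstenberg's $\times2,\times3$ conjecture for pairs of rational maps, and we give an application to the probability of tending to infinity.

## 1 Introduction

### 1.1 Background

This paper is about random compositions of **finitely many** rational maps on the Riemann sphere $\widehat{\mathbb C}$, and about the measures which they preserve on average.

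Fornaess and Sibony [FS] found that continuous noise makes the probability of tending to an attractor depend continuously on the initial point. Sumi [Su] explained this *cooperation principle* by the emptiness of the kernel Julia set, the largest forward invariant subset of the Julia set of the semigroup. Sumi and Watanabe [SW] extended the principle to Markov systems. They verify its hypothesis when the system contains a holomorphic family of maps or satisfies a separation condition.

A non-empty kernel Julia set carries a stationary measure. So one would like to know which stationary measures can live on the Julia set of an arbitrary finite system. A single rational map has uncountably many fractal ergodic measures with positive exponent. We prove that **a second map, with a different measure of maximal entropy, destroys all of them**.

Stationary measures have been classified on homogeneous spaces [BFLM], [BQ]. Hyperbolic ones have been classified for diffeomorphisms and automorphisms of surfaces [BRH], [CD], [Ne]. Those arguments use invertibility and distinct Lyapunov exponents, and a rational map offers neither. See [GK] for pathologies caused by non-invertibility.

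Our problem is closer to Furstenberg's conjecture on measures on the circle invariant under $z^2$ and $z^3$. The theorem of Rudolph and Johnson [Ru], [Jo] settles the case of positive entropy. The non-linear versions of Hochman [Ho1] and Hochman and Shmerkin [HS] also assume positive entropy, and they concern one real dimension. Cabrera and Makienko [CM, Open question 6] asked whether two rational maps with a common non-discrete ergodic measure must share their measure of maximal entropy. Blaschke products fixing $0$ show that smooth exceptions exist. We prove that for positive exponents there are no others. The rigidity theorems in [Le], [DFG], [JX] and [BH] concern Julia sets, repellers and measures of maximal entropy, whereas our measure is arbitrary.

### 1.2 Main results

We use the framework of [SW]. Let $\tau=(\tau_{ij})_{i,j=1}^m$ be finitely supported measures on the set of rational maps of degree at least two, such that $\sum_j\tau_{ij}$ has mass one for each $i$. From the state $(z,i)$ we move to $(f(z),j)$ with probability $\tau_{ij}(\{f\})$. We assume that the graph with edges $\{(i,j):\tau_{ij}\ne0\}$ is strongly connected, and we call $\tau$ a *finite irreducible system*. The case $m=1$ is the i.i.d. case.

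Let $H_i^j$ be the set of compositions along paths from $i$ to $j$. Let $\mu_f$ be the measure of maximal entropy of $f$.

**Definition 1.1.** The system $\tau$ is *non-degenerate* if for some $i$ there are $f,g\in H_i^i$ with $\mu_f\neq\mu_g$.

A *stationary measure* is a family $\nu=(\nu_i)$ of measures on $\widehat{\mathbb C}$, of total mass one, with $\nu_j=\sum_i\int f_*\nu_i\,d\tau_{ij}(f)$. Its *Lyapunov exponent*, computed in the spherical metric, is
$$\lambda(\nu)=\sum_{i,j}\iint\log\|Df(z)\|\,d\nu_i(z)\,d\tau_{ij}(f).$$

**Main Result 1.** Let $\tau$ be a non-degenerate finite irreducible system, and let $\nu$ be an ergodic stationary measure with $\lambda(\nu)>0$. Then exactly one of the following holds.

1. Each $\nu_i$ has finite support.
2. Each $\nu_i$ is absolutely continuous with respect to length on a real algebraic curve $C_i$, and $f(C_i)\subset C_j$ for all $f\in\operatorname{supp}\tau_{ij}$.
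3. Each $\nu_i$ is equivalent to spherical area.

The curves may be reducible. All three cases occur (Example 7.3). The semigroup generated by $f$ and $f^2$ shows that non-degeneracy cannot be dropped.

**Main Result 2.** Let $f,g$ be rational maps of degree at least two with $\mu_f\ne\mu_g$. Let $\nu$ be a probability measure which is invariant under both and ergodic for the pair. If $\int\log\|Df\|\,d\nu>0$, then $\nu$ is finitely supported, or absolutely continuous on a real algebraic curve invariant under $f$ and $g$, or equivalent to area. If $f$ is hyperbolic, the assumption on the exponent is unnecessary.

No entropy assumption is made here. Furstenberg's original conjecture is not covered, because $\mu_{z^2}=\mu_{z^3}$.

For a polynomial system, let $\mathbb T_{\infty,\tau}(z,i)$ be the probability that the orbit starting at $(z,i)$ tends to infinity.

**Main Result 3.** Let $\tau$ be a non-degenerate finite irreducible system of polynomials. Suppose that there are no non-empty proper real algebraic sets $C_i\subset\mathbb C$ with $f(C_i)\subset C_j$ for all $f\in\operatorname{supp}\tau_{ij}$. Then every stationary measure has exponent at most $0$. For **every** initial state, the upper Lyapunov exponent of the random orbit is almost surely at most $0$. Moreover, $\mathbb T_{\infty,\tau}$ is continuous unless some ergodic stationary measure has exponent exactly $0$.

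We do not classify measures of exponent zero, so the last alternative is not excluded here.

### 1.3 Organization

In Section 2 we construct parametrizations $\Psi_n:\mathbb C\to\widehat{\mathbb C}$ of unstable manifolds, and leafwise measures on them. These constructions follow [LM], [Ma], [LY] and [KS].

In Section 3 we use Levin's theorem to show that $\Psi_n$ remembers a definite proportion of the random choices. Each of the next two sections contradicts this fact unless $\nu$ is smooth. In Section 4 we prove that the leafwise measures are Haar measures of real subspaces of $\mathbb C$. The use of sceneries and of entropy across scales is inspired by [Ho1], [Ho2] and [HS]. In Section 5 we exclude zero-dimensional measures and zero-dimensional uncountable families of curves.

In Section 6 we prove that the remaining curves are algebraic, adapting ideas of Inou [In] and Eremenko [Er]. Section 7 contains the proofs of the main results.

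## 2 Preliminaries

In this section we fix the setting and collect the tools. The Markov case will be reduced to the i.i.d. case by taking first returns to a vertex. For this reason we allow countable supports.

**Setting 2.1.** Until the end of Section 6, $G_0$ is a semigroup generated by finitely many rational maps of degree at least two, and $\tau$ is a probability measure on $G_0$ with $\int\log\deg f\,d\tau<\infty$. The semigroup $G$ generated by the atoms of $\tau$ contains two maps with different measures of maximal entropy. The measure $\nu$ is $\tau$-stationary, ergodic and **non-atomic**, and has exponent $\lambda>0$.

The word length of $f\in G_0$ is at most $\log_2\deg f$. Hence the Shannon entropy $H(\tau)$ is finite, and the logarithm of the spherical Lipschitz constant is $\tau$-integrable. We write $I(\cdot\,;\cdot)$ for mutual information, $D(z,r)$ for Euclidean discs, and $\propto$ for equality up to a positive factor.

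### 2.1 Measures of maximal entropy

Let $\omega$ be normalized spherical area. For $h\in G_0$ write $\mu^h=h^*\omega/\deg h=\omega+dd^cu_h$. Defining the potentials along words by $u_{h\circ g}=u_g+(u_h\circ g)/\deg g$, we get
$$\|u_h\|_\infty\le C,\qquad \|u_{h\circ g}-u_g\|_\infty\le C/\deg g .\tag{2.1}$$
Thus $\mu^{h\circ f^L}\to\mu_f$ as $L\to\infty$, and the potentials converge uniformly, uniformly in $h$. Pull-backs pass to the limit when the maps converge locally uniformly and the potentials converge uniformly.

A map is *exceptional* if it is a Lattès map, or is conjugate to $z^{\pm d}$ or to a Chebyshev polynomial up to sign. A *symmetry* of $\mu_f$ is a holomorphic map $\sigma$, defined on a disc meeting the Julia set $J(f)$, with $\sigma^*\mu_f\propto\mu_f$.

**Theorem 2.2** (Levin [Le]; see [DFG, Theorem 2.1]). If $f$ is not exceptional, then every normal family of symmetries of $\mu_f$ on a given disc, without constant limit functions, is finite.

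**Lemma 2.3.**

(i) If $f$ and all $f^n\circ g$ $(n\ge1)$ are exceptional, then $g$ is a self-covering of the Euclidean orbifold of $f$. In particular $g$ is affine in its flat charts.

(ii) $G$ contains a non-exceptional map.

*Proof.* (i) For an exceptional map $h$, let $r_h(y)$ be the least common multiple of the local degrees of the iterates of $h$ over $y$. Then $r_h(h(z))=\deg_z(h)\,r_h(z)$, we have $\sum_y(1-1/r_h(y))=2$, and the finite values of $r_h$ are at most $6$; see [Mi].

Let $h=f^n\circ g$ with $n$ large. Its local degrees over $y$ are multiples of those of $f^n$, so $r_h\ge r_f$. The sum formula gives $r_h=r_f$. Comparing the covering identities for $h$ and $f^n$ gives the one for $g$.

(ii) Otherwise all elements of $G$ are self-coverings of one Euclidean orbifold. Unless its signature is $(\infty,\infty)$, they share their measure of maximal entropy, which is the flat area or the arcsine law.

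In the remaining case they have the form $az^{\pm d}$. Along a stationary orbit, $\log|x_n|=\alpha_n\log|x_0|+\beta_n$, where $|\alpha_n|\ge2^n$ and $\alpha_n,\beta_n$ depend only on the maps. Hence $\log|x_0|=-\lim\beta_n/\alpha_n$ in probability. Since $x_0$ is independent of the maps, $|x_0|$ is constant. So all the maps preserve one circle, and again they share their measure of maximal entropy. ∎

### 2.2 Unstable manifolds

After a generic rotation we have $\int\log(1+|z|)\,d\nu<\infty$. Let $(x_n,f_n)_{n\in\mathbb Z}$ be the ergodic stationary process in which $x_n$ has law $\nu$, $x_{n+1}=f_n(x_n)$, and $f_n$ has law $\tau$ independently of the past. Put
$$f_{j,n}=f_{n-1}\circ\dots\circ f_j,\qquad a_{j,n}=f_{j,n}'(x_j),\qquad a_j=f_j'(x_j).$$
The symbol $w_n$ denotes the word $(f_0,\dots,f_{n-1})$. It acts as $f_{0,n}$, and its probability is $\tau(w_n)$.

Fix a large constant $K_0$. Let $Q_j$ be the largest dyadic square containing $x_j$, of side $s_j\le1$, such that $f_j$ is finite and univalent on the concentric disc of radius $K_0s_j$. By Koebe's theorem we can choose $K_0$ so that
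$$\Big|\log\frac{f_j(z)-x_{j+1}}{a_j(z-x_j)}\Big|\le\frac{\lambda|z-x_j|}{4s_j}\le\frac\lambda2\qquad(z\in Q_j).\tag{2.2}$$

Cauchy's estimates give $s_j\ge c\min(1,|a_j|)\operatorname{Lip}(f_j)^{-2}(1+|x_{j+1}|)^{-3}$. So $\log s_j$ is integrable, and $b_j=(f_j,Q_j)$ has finite entropy. By Fubini's theorem, after a generic translation $\log\operatorname{dist}(x_j,\partial Q_j)$ is integrable, and both coordinates of $\nu$-almost every point are normal in base $2$.

**Lemma 2.4.** The following hold almost surely.

(i) The limit $\Psi_n(\xi)=\lim_{j\to-\infty}f_{j,n}(x_j+\xi/a_{j,n})$ exists locally uniformly on $\mathbb C$. It satisfies $\Psi_n(0)=x_n$, $\Psi_n'(0)=1$ and $f_n\circ\Psi_n(\xi)=\Psi_{n+1}(a_n\xi)$.

(ii) The set $U_n=\{\xi:\Psi_j(\xi/a_{j,n})\in Q_j\text{ for all }j<n\}$ contains $D(0,e^{-o(|n|)})$, and $\Psi_n$ is injective on $U_n$. Every orbit $(z_j)_{j\le n}$ of the maps $f_j$ with $z_j\in Q_j$ for all $j<n$ has the form $z_j=\Psi_j(\xi/a_{j,n})$ with $\xi\in U_n$.

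(iii) The map $f_{j,n}$ is injective on $Q_{j,n}=\{z:f_{j,i}(z)\in Q_i\text{ for }j\le i<n\}$. Uniformly in $0\le j<n$,
$$D(x_j,e^{-\lambda(n-j)-o(n)})\subset Q_{j,n}\subset D(x_j,e^{-\lambda(n-j)+o(n)}).$$

*Proof.* Fix a small $\varepsilon>0$. By the ergodic theorem there is a random $C$ with
$$\operatorname{dist}(x_j,\partial Q_j)\ge e^{-\varepsilon|j|}/C,\qquad \big|\log|a_{j,n}|-\lambda(n-j)\big|\le\varepsilon(|j|+|n|)+C .$$
Hence $\sum_{i<n}\big(|a_{i,n}|\operatorname{dist}(x_i,\partial Q_i)\big)^{-1}=O(e^{3\varepsilon|n|})$.

Let $|\xi|$ be at most a small multiple of $e^{-3\varepsilon|n|}$. Induction with (2.2) shows that the orbit of $x_j+\xi/a_{j,n}$ lies in $Q_i\cap\overline{D(x_i,2|\xi/a_{i,n}|)}$ for $j\le i<n$. The errors in (2.2) are dominated by the terms of the series above. This gives the inner inclusions and convergence near $0$. The functional equation extends the convergence to $\mathbb C$.

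Conversely, let $z_i\in Q_i$ be an orbit for $j\le i<n$. By (2.2), $|z_i-x_i|=O(e^{-\lambda(n-i)/2+\varepsilon(|i|+|n|)})$. So the errors in (2.2) add up to $O(\varepsilon|n|+1)$, which gives the outer inclusion. For $j=-\infty$ it follows that $\xi=\lim_{i\to-\infty}a_{i,n}(z_i-x_i)$ exists, and then $z_i=\Psi_i(\xi/a_{i,n})$. The injectivity statements follow from the injectivity of $f_i$ on $Q_i$. ∎

The map $\Psi_n$ depends only on the past, so it is independent of $f_n,f_{n+1},\dots$. Given $b_j$, the point $x_{j+1}$ determines $x_j$, and $\Psi_{j+1}$ determines $\Psi_j$.

Let $R_n$ be the event that, for $0\le j\le n$, the above inclusions hold for $U_j$ and $Q_{j,n}$, that $|x_j|\le e^{o(n)}$, and that $\log|a_{j,n}|=\lambda(n-j)+o(n)$. Here $o(n)$ is one deterministic sequence. By Egorov's theorem we can choose it so that almost surely $R_n$ holds for all large $n$. On $R_n$, Koebe's theorem bounds the Taylor coefficients of $\Psi_j$ of each fixed order by $e^{o(n)}$. It also gives
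$$w_n=\Psi_n(a_{0,n}\Psi_0^{-1}),\qquad(\Psi_0^{-1})'=1+O(e^{-\lambda n+o(n)})\qquad\text{on }D(x_0,e^{-\lambda n-o(n)}).\tag{2.3}$$

### 2.3 Entropy and leafwise measures

Let $\mathcal P_n=\sigma(b_j:j<n)$, and let $\nu^{\mathcal P}$ be the law of $x_0$ given $\mathcal P_0$. For a vector $z$, let $z^{[t]}$ be the dyadic cube of side $2^{-t}$ containing it. Write the entropy rate of $(b_n)$ as $H(\tau)+\delta\lambda$, where $\delta\ge0$.

**Lemma 2.5.**

(i) $I(w_n;x_n)=o(n)$.

(ii) Almost surely $\nu$ and $\nu^{\mathcal P}$ have local dimension $\delta$ at $x_0$. Consequently $I(\mathcal P_0;x_0^{[t]})=o(t)$.

(iii) Let $\varepsilon>0$. Almost surely, for all large $n$ and all $r\le e^{-2\lambda n}$,
$$\nu(D(x_n,e^{2\lambda n}r))\ge e^{-\varepsilon n}\nu(D(x_0,r)).$$

*Proof.* (i) By Lemma 2.4, $(b_1,b_2,\dots)$ and $(x_1,f_1,f_2,\dots)$ determine each other. So $H(b_0\mid x_1)$ equals the entropy rate. Since $H(b_0,\dots,b_{n-1}\mid x_n)=nH(b_0\mid x_1)$, we get $I(b_0,\dots,b_{n-1};x_n)=o(n)$.

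(ii) The probability of the observed word $(b_0,\dots,b_{n-1})$ is $\tau(w_n)\nu(Q_{0,n})$. Its probability given $\mathcal P_0$ is $\tau(w_n)\nu^{\mathcal P}(Q_{0,n})$. Both are $e^{-n(H(\tau)+\delta\lambda)+o(n)}$, by the Shannon–McMillan–Breiman and Birkhoff theorems. Lemma 2.4(iii) now gives the local dimensions. As $H(x_0^{[0]})<\infty$, both $H(x_0^{[t]})$ and $H(x_0^{[t]}\mid\mathcal P_0)$ equal $\delta t\log2+o(t)$.

(iii) By Birkhoff's theorem,
$$\mathbb P(b_0,\dots,b_{n-1}\mid x_n)=\prod_{j<n}\mathbb P(b_j\mid x_{j+1})\le e^{\varepsilon n/2}\tau(w_n)$$
for all large $n$. Fix the maps $(f_n)_{n\geq 0}$, and let $E_N$ be the set of initial points for which this holds for all $n\ge N$. For $X\subset E_N\cap Q_{0,n}$, integration over $w_n(X)$ gives $\nu(X)\le e^{\varepsilon n/2}\nu(w_n(X))$. Almost surely $x_0$ is a $\nu$-density point of some $E_N$. Take $X=E_N\cap D(x_0,r)$ and use (2.3). ∎

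A *past* is a sequence $p=((x_j)_{j\le0},(f_j)_{j<0})$. Let $p+\xi$ be the past with the same maps and with the points $\Psi_j(\xi/a_{j,0})$. The atom of $p$ in $\sigma(\mathcal P_{-n},f_{-n},\dots,f_{-1})$ is $\{p+\xi:\xi\in a_{-n,0}U_{-n}\}$. These sets of $\xi$ increase with $n$ and eventually contain any compact set. The conditional measures on the atoms are therefore the normalized restrictions of one Radon measure $\eta_0$ on $\mathbb C$, defined up to a factor. We call it the *leafwise measure*. It has the following properties.

- We have $0\in\operatorname{supp}\eta_0$ and $\nu^{\mathcal P}\propto(\Psi_0)_*(\eta_0|_{U_0})$.
- We have $\eta_{n+1}\propto(a_n)_*\eta_n$, because $f_n$ is independent of the past.
- An almost sure property of pasts holds at $p+\xi$ for $\eta_0$-almost every $\xi$. The leafwise measure of $p+\xi$ is the image of $\eta_0$ under $\zeta\mapsto\Psi_0'(\xi)(\zeta-\xi)$.

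For a Radon measure $\theta$, put $W(\theta)=\{v\in\mathbb C:\theta(\cdot+v)\propto\theta\}$.

**Lemma 2.6.** Almost surely $W=W(\eta_0)$ is a real subspace of a constant dimension $d\in\{0,1,2\}$, and translations by $W$ preserve $\eta_0$. Either $\eta_0$ is almost surely Haar measure on $W$, or almost surely all cosets of $W$ are $\eta_0$-null.

*Proof.* Suppose that $F$ is a measurable function with $F(a_*\theta)=|a|F(\theta)$. By Poincaré recurrence, $F(\eta_0)\in\{0,\infty\}$ almost surely.

Apply this first to the distance between distinct components of the closed group $W$. This shows that $W$ is connected. Next write $\eta_0(\cdot+v)=e^{\chi(v)}\eta_0$ and apply it to $1/\|\chi\|$. This shows that $\chi=0$. The dimension is constant by ergodicity.

Finally, suppose that with positive probability some coset has positive mass. Recentring at a typical point of the coset, we see that with positive probability $0$ is an $\eta_0$-density point of $W$. On that event, for every $\varepsilon>0$, the number
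$$\sup\{r:\eta_0(W\cap D(0,s))\ge(1-\varepsilon)\eta_0(D(0,s))\text{ for all }s\le r\}$$
is positive, hence infinite. So $\eta_0$ is carried by $W$. By ergodicity this holds almost surely. ∎

Let $\mathcal M$ be the space of Radon measures whose support contains $0$, modulo factors. We give it the vague topology, normalizing by a fixed bump function at $0$. Write $\theta^{x,s}$ for the image of $\theta$ under $z\mapsto(z-x)/s$. For random elements of $\mathcal M$, the notation $\theta\approx\theta'$ means that their distance tends to $0$ in probability.

**Lemma 2.7.** Let $t$ be independent of the process and uniform in $\{0,\dots,T-1\}$, and let $T\to\infty$.

(i) Let $\mathcal M_*\subset\mathcal M$ be invariant under multiplication by $\mathbb C^*$ and contain $\eta_0$ almost surely. Then $\eta_0^{0,2^{-t}}$ is tight in $\mathcal M_*$.

(ii) $\nu^{x_0,2^{-t}}\approx\eta_0^{0,2^{-t}}$.

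*Proof.* (i) Let $j$ be the first time with $|a_{0,j}|\ge2^t$. Then $\eta_0^{0,2^{-t}}\propto(2^t/a_{0,j})_*\eta_j$. Each $j$ corresponds to at most $1+\log_2^+|a_{j-1}|$ values of $t$, and this quantity is integrable. Take a large compact set $\mathcal K\subset\mathcal M_*$ and a large number $M$. By the ergodic theorem, the set of $t$ for which $\eta_j\notin\mathcal K$ or $|a_{j-1}|>M$ has small upper density. For the other $t$, the measure lies in the compact set $\{s_*\theta:\theta\in\mathcal K,\ 1/M\le|s|\le1\}$.

(ii) By (i) and $\Psi_0'(0)=1$, we have $\eta_0^{0,2^{-t}}\approx(\nu^{\mathcal P})^{x_0,2^{-t}}$. Fix $M$. By Lemma 2.5(ii) and the chain rule, $I(\mathcal P_0;x_0^{[t+M]}\mid x_0^{[t-M]})$ tends to $0$ on average over $t$. By Pinsker's inequality, the normalized restrictions of $\nu$ and $\nu^{\mathcal P}$ to $x_0^{[t-M]}$ give asymptotically equal masses to the squares of side $2^{-t-M}$. By normality of its digits, $x_0$ is at distance at least $2^{-t+M/2}$ from the boundary of $x_0^{[t-M]}$ with limiting probability $1-O(2^{-M/2})$. Now let $M\to\infty$ and use tightness. ∎

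## 3 The information carried by unstable manifolds

By Lemma 2.5(i), the point $x_n$ forgets almost all of the word $w_n$. In this section we show that $\Psi_n$ does not, and we derive two quantitative forms of this fact.

### 3.1 Positive information rate

**Proposition 3.1.** The limit $\beta=\lim I(w_n;\Psi_n)/n$ exists and is positive.

*Proof.* The numbers $\beta_n=I(f_0;\Psi_n\mid f_1,\dots,f_{n-1})$ are non-increasing, and $I(w_n;\Psi_n)=\beta_1+\dots+\beta_n$. So the limit exists. Suppose that it is $0$. By Lemma 2.3 we can choose $f,g\in G$ with $f$ non-exceptional and $\mu_f\ne\mu_g$.

*Step 1: a coupling.* Choose a compact set $\mathcal K$ of non-constant holomorphic maps $\mathbb C\to\widehat{\mathbb C}$ with $\mathbb P(\Psi_0\in\mathcal K)>3/4$. Let $v,v'$ be words of positive probability with the same length $L$ and the same degree. We have
$$I(w_L;\Psi_n\mid f_L,\dots,f_{n-1})=\beta_n+\dots+\beta_{n-L+1}\to0 .$$
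By Pinsker's inequality there are $n$ and a word $u$ such that the laws of $\Psi_n$ given $w_n=u\circ v$ and given $w_n=u\circ v'$ differ by less than $1/2$ on every set. Each law gives mass more than $3/4$ to the corresponding image of $\mathcal K$. So the two images meet. That is,
$$u\circ v\circ\Theta(\xi)=u\circ v'\circ\Theta'(s\xi)\qquad\text{for some }\Theta,\Theta'\in\mathcal K,\ s\in\mathbb C^* .$$

Since the degrees are equal, $\Theta^*\mu^{u\circ v}=\Theta'(s\,\cdot)^*\mu^{u\circ v'}$. By Jensen's formula and (2.1), the Ahlfors–Shimizu characteristics satisfy $T_\Theta(r)=T_{\Theta'}(|s|r)+O(1)$, with a uniform constant. On $\mathcal K$, the value $T_\Theta(1)$ is bounded and $T_\Theta(r)\to\infty$ uniformly. Hence $|s|$ and $1/|s|$ are bounded independently of $v$ and $v'$.

Apply this to $v=f^l\circ g^l\circ f^j$ and $v'=g^l\circ f^j\circ f^l$, and let $l\to\infty$. Put $m_j=(f^j)^*\mu_g/\deg f^j$. We obtain
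$$\Theta_j^*m_j=(\Theta_j')^*\mu_f ,$$
where $\Theta_j$ and $\Theta'_j$ lie in a compact set of non-constant maps that does not depend on $j$.

*Step 2: maps close to the identity.* The potentials of $m_j$ converge uniformly to those of $\mu_f$. Along a subsequence, $\Theta_j\to\Theta$ and $\Theta_j'\to\Theta'$, with $\Theta^*\mu_f=(\Theta')^*\mu_f$. Take local inverses at a point of the support of this measure which is critical for neither map. Then the maps $\Theta\circ(\Theta')^{-1}\circ\Theta_j'\circ\Theta_j^{-1}$ converge to the identity on a disc meeting $J(f)$, and they pull $\mu_f$ back to $m_j$.

In this disc choose a repelling periodic point of $f$ outside the critical orbits. Work in its linearizing coordinate, and let $D$ be a small disc centred at $0$. Preimages of the point are dense in $J(f)$. So for some $q$ there are two distinct univalent inverse branches $\varphi_1,\varphi_2:3D\to\frac12D$ of $f^q$, with $\varphi_1(z)=z/\Lambda$.

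By Theorem 2.2 there is a small $\varepsilon>0$ such that the identity is the only symmetry of $\mu_f$ with $|\sigma-\mathrm{id}|\le\varepsilon$ on $2D$. Call a holomorphic map $\rho$ on $2D$ a *$j$-map* if $|\rho-\mathrm{id}|\le\varepsilon$ and $\rho^*\mu_f\propto m_j$. We have just found $j$-maps for infinitely many $j$.

A limit of $j$-maps as $j\to\infty$ is a symmetry. So $j$-maps converge locally uniformly to the identity. For large $j$ this has two consequences. First, there is at most one $j$-map, by Theorem 2.2 applied to $\rho\circ\tilde\rho^{-1}$. Second, if $\rho$ is a $(j+q)$-map, then $\varphi_i^{-1}\circ\rho\circ\varphi_i$ is a $j$-map. Hence for all large $j$ in some residue class modulo $q$ there is exactly one $j$-map $\rho_j$, and
$$\rho_{j+q}\circ\varphi_i=\varphi_i\circ\rho_j\qquad(i=1,2).$$

*Step 3: conclusion.* The relation for $i=1$ gives $\rho_j'(z)=\rho_{j+lq}'(\Lambda^{-l}z)$, which tends to $1$ as $l\to\infty$. So $\rho_j(z)=z+t_j$, with $t_{j+q}=t_j/\Lambda$.

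Suppose that $t_j\ne0$. The relation for $i=2$ reads $\varphi_2(z+t_j)-\varphi_2(z)=t_j/\Lambda$. Letting $j\to\infty$ gives $\varphi_2(z)=z/\Lambda+t$, with $t\neq0$. Hence the Poincaré function $\Pi$ of the periodic point has period $\Lambda t$. Multiplication by $\Lambda$ preserves $\Pi^*\mu_f$ up to a factor. So all translations by $\Lambda^{-l}t$ preserve $\Pi^*\mu_f$. This contradicts Theorem 2.2.

Thus $t_j=0$, so $m_j\propto\mu_f$ on $D$, and $\mu_g\propto\mu_f$ on $f^j(D)$. Along the residue class, the sets $f^j(D)$ increase to the complement of at most two points. Therefore $\mu_g=\mu_f$, a contradiction. ∎

### 3.2 Finite precision

Given integers $k_0$ and $C_0$, let $Z_n$ be the dyadic cube of side $2^{-C_0n}$ containing the $k_0$-jet of $\Psi_n$ at $0$. If the jet has norm larger than $2^n$, let $Z_n$ be a default symbol. Thus $Z_n$ takes $e^{O(n)}$ values.

**Lemma 3.2.** There are $k_0$ and $C_0$ such that $I(w_n;Z_n)\ge\beta n/2$ for all large $n$.

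*Proof.* The difference $I(w_n;\Psi_n)-I(w_n;Z_n)$ is at most
$$I(b_0,\dots,b_{n-1};\Psi_n\mid Z_n)=\sum_{j=1}^n\big[H(b_{j-1}\mid Z_n,b_j,\dots,b_{n-1})-H(b_0\mid\Psi_1)\big].$$
By martingale convergence there are $k_0$ and a finite partition $\mathcal A$ of the space of $k_0$-jets, with null boundaries, such that $H(b_0\mid\mathcal A(\Psi_1))\le H(b_0\mid\Psi_1)+\beta/4$.

The symbols $b_j,\dots,b_{n-1}$ determine the inverse $\varphi$ of $f_{j,n}|_{Q_{j,n}}$, and $\Psi_j(\xi)=\varphi\circ\Psi_n(\xi/\varphi'(x_n))$. On $R_n$, the map $\varphi$ is univalent on $D(x_n,e^{-o(n)})$ and $|\varphi'(x_n)|=e^{O(n)}$. So the $k_0$-jet of $\Psi_j$ is a function of the $k_0$-jet of $\Psi_n$, with Lipschitz constant $e^{O(n)}$ on the cube $Z_n$. The implied constant does not depend on $C_0$.

Take $C_0$ large. Then on $R_n$ the data $Z_n,b_j,\dots,b_{n-1}$ determine the $k_0$-jet of $\Psi_j$ up to $o(1)$. Hence they determine $\mathcal A(\Psi_j)$ with probability $1-o(1)$, uniformly in $j$. By Fano's inequality, each term of the sum is at most $\beta/4+o(1)$. ∎

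**Lemma 3.3.**

(i) For $\nu$-almost every $x$, the law of $\Psi_0$ given $x_0=x$ is not a point mass.

(ii) There are $k\ge2$, $c>0$ and events $\Omega_n\subset R_n$ with the following properties. Almost surely $\Omega_n$ holds for all large $n$. If $Y_n$ is the coefficient of $\xi^k$ in $\Psi_n$, then for all large $n$ and every Borel function $y$,
$$\mathbb P\big(\Omega_n\cap\{|Y_n-y(x_n)|<e^{-\lambda n/4}\}\big)\le e^{-cn}.$$

*Proof.* (i) Let $E$ be the set where the conditional law is a point mass. If $x_1\in E$, then $\Psi_0$ is determined by $(x_0,f_0)$. Since $f_0$ is independent of $\Psi_0$, it follows that $x_0\in E$ almost surely. By ergodicity, $\nu(E)\in\{0,1\}$. Proposition 3.1 and Lemma 2.5(i) exclude the value $1$.

(ii) Let $k$ be the least order for which the coefficient of $\Psi_0$ is not a function of $x_0$. The functional equation gives
$$Y_j=a_j^{k-1}Y_{j+1}+F(f_j,x_j)\tag{3.1}$$
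for a measurable function $F$. There are $p,s>0$ and a set of $x$ of measure larger than $p$ on which, given $x_0=x$, the variable $Y_0$ lies in any disc of radius $3s$ with probability at most $1-2p$.

Choose $L$ and a function $\widehat Y_0$ of $(x_0,b_{-1},\dots,b_{-L})$ with $\mathbb P(|Y_0-\widehat Y_0|>s)<p^3/8$. By Markov's inequality there is a set $E$ with $\nu(E)>p/2$ such that, given $x_0\in E$, the variable $\widehat Y_0$ lies in any disc of radius $2s$ with probability at most $1-p$.

Put $M=\lfloor n/(5k)\rfloor$ and consider the times $n-M<j\le n$. Let $\Omega_n$ be the part of $R_n$ on which $x_j\in E$ for at least $pM/2$ of these times, and $|Y_j-\widehat Y_j|>s$ for at most $p^2M/4$ of them. By the ergodic theorem, almost surely $\Omega_n$ holds for all large $n$.

Define $y_j$ backwards by (3.1), starting from $y_n=y(x_n)$. It is measurable with respect to $\mathcal B_j=\sigma(x_n,b_j,\dots,b_{n-1})$. Let $X_j$ be the indicator of $\{|\widehat Y_j-y_j|>2s\}$. By the Markov property, $\mathbb E(X_j\mid\mathcal B_j)\ge p\mathbf 1_E(x_j)$.

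On the event in the statement, $|Y_j-y_j|=|a_{j,n}|^{k-1}|Y_n-y_n|<s$ at all the times considered. Therefore
$$\sum_j\big(\mathbb E(X_j\mid\mathcal B_j)-X_j\big)\ge p^2M/4 .$$
Since $X_j$ is $\mathcal B_{j-L}$-measurable, this sum splits into $L$ sums of bounded martingale differences. Azuma's inequality gives the claim. ∎

## 4 The leafwise measures are Haar measures

In this section we rule out the second alternative of Lemma 2.6. The idea is as follows. If two words send a typical point to nearby points with nearly equal derivatives, then $\nu$ has the same scenery at both images. So the images can differ only in the direction $W$. This leaves no room for the information found in Lemma 3.2.

**Proposition 4.1.** Almost surely $\eta_0$ is Haar measure on $W(\eta_0)$. In particular $\delta=d$.

*Proof.* Suppose not. Then $d\le1$. Let $\mathcal M_*$ be the set of $\theta\in\mathcal M$ for which $W(\theta)$ is a $d$-dimensional subspace that preserves $\theta$ and has only null cosets. Almost surely $\eta_0\in\mathcal M_*$. Throughout the proof, estimates hold with probability tending to one as $n\to\infty$.

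*Step 1: a random polynomial.* Fix an integer $A$ with $(A-2)\log2>\lambda$. Put $T=(2A(k_0+1)+C_0)n$, and fix an integer $K>T/n$. Let $\rho=2^{-l}$, where $l$ is independent of everything and uniform among the integers in $[An,2An)$.

Resample the past conditionally on $\mathcal P_0$, independently of the future maps. Call the result $p$, and denote its objects by $\Psi,U,\eta,W$. The actual past is $p+\zeta$. Given $p$, the law of $\zeta$ is proportional to $\eta|_U$. Put $\mathcal F=\sigma(p,\zeta+W,\rho)$. The word $w=w_n$ is independent of $\mathcal F$.

Let $\alpha=(w\circ\Psi)'(\zeta)=a_{0,n}\Psi'(\zeta)$. Let $q$ be the Taylor polynomial of degree $K$ of
$$\xi\mapsto w\circ\Psi(\zeta+\rho\xi)=\Psi_n(\alpha\rho\xi).$$
If a non-constant coefficient has modulus larger than $1$, put $q=x_n$ instead. Thus $H(q^{[0]})=O(1)$. We have $2^{-2An}\le|\alpha|\rho\le2^{-2n}$. So the replacement does not occur, and the Taylor remainder is $o(2^{-T})$ on the unit disc.

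The $j$-th coefficient of $\Psi_n$ is $q_j/q_1^j$. Hence $q^{[T]}$ determines $Z_n$ up to $O(1)$ choices, and Fano's inequality gives $H(Z_n\mid q^{[T]})=o(n)$. By Lemma 3.2 it is enough to prove
$$I(w;q^{[T]}\mid\mathcal F)=o(n).\tag{4.1}$$

*Step 2: two nearby samples.* Let $\tilde\alpha$ be the cell of $\log\alpha$ in a grid of mesh $1/n$, with a default value if $|\log|\alpha||>2\lambda n$. Then $H(\tilde\alpha)=O(\log n)$. Let $t$ be uniform in $\{0,\dots,T-1\}$. Let $(w',\zeta')$ be a conditionally independent copy of $(w,\zeta)$ given $\mathcal F,t,\tilde\alpha,q^{[t]}$, and denote its objects by $\alpha',q'$. Then $\zeta'-\zeta\in W$ and $\alpha'/\alpha\to1$. The polynomial
$$\Delta=2^t(q'-q)$$
has bounded coefficients. We claim that its distance from the space of **constant** polynomials with values in $\alpha W$ tends to $0$ in probability.

Let $\kappa$ be the normalized restriction of $\eta^{\zeta,\rho}$ to the unit disc. It is $\mathcal F$-measurable, because $\eta$ is $W$-invariant. By Lemma 2.7(i), $\eta^{\zeta,\rho}$ is tight in $\mathcal M_*$. Given everything so far, draw $\xi$ with law $\kappa$.

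The set $U$ is a neighbourhood of $\zeta$, so $\zeta+\rho\xi\in U$. Moreover
$$\int_{D(z,\rho)}\frac{d\eta(\zeta)}{\eta(D(\zeta,\rho))}\le C\qquad\text{for every }z,$$
since $D(z,\rho)$ is covered by a bounded number of sets of diameter less than $\rho$. Hence, on the event $\zeta+\rho\xi\in U$, the law of $(p,\zeta+\rho\xi,w,t)$ is at most $C$ times the law of $(p,\zeta,w,t)$. The same holds for $(p,\zeta'+\rho\xi,w',t)$. So Lemma 2.7 applies at time $n$ to the two orbits ending at
$$y=w\circ\Psi(\zeta+\rho\xi),\qquad y'=w'\circ\Psi(\zeta'+\rho\xi).$$

The derivatives of $w\circ\Psi$ and $w'\circ\Psi$ at these two arguments are both $\alpha(1+o(1))$. The arguments differ by an element of $W$. Therefore, with $\theta=\eta^{\zeta+\rho\xi,\,2^{-t}/\alpha}$,
$$\nu^{y,2^{-t}}\approx\theta\approx\nu^{y',2^{-t}},$$
and $\theta$ is tight in $\mathcal M_*$. The two outer measures differ by the translation $2^t(y'-y)=\Delta(\xi)+o(1)$. On compact subsets of $\mathcal M_*$ the map $\theta\mapsto W(\theta)$ is continuous, since its graph is closed and the dimension is fixed. Here $W(\theta)=\alpha W$. By compactness,
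$$\operatorname{dist}(\Delta(\xi),\alpha W)\to0\quad\text{in probability}.$$

Consider a limit in law $(\Delta_\infty,W_\infty,\eta_\infty)$ of $(\Delta,\alpha W,\eta^{\zeta,\rho})$. Then $\eta_\infty\in\mathcal M_*$, and $\Delta_\infty$ maps $\operatorname{supp}\eta_\infty\cap D(0,1)$ into $W_\infty$. If $d=0$, this set is infinite, so $\Delta_\infty=0$. If $d=1$, it contains segments of infinitely many parallel lines. But the preimage of a line under a non-constant polynomial is a real algebraic curve, which contains only finitely many lines. So $\Delta_\infty$ is a constant in $W_\infty$. This proves the claim.

*Step 3: counting entropy.* Fix $M$. Given $q'$ and $\alpha'$, the claim confines $q$ to $O_K(2^{dM})$ cubes of side $2^{-t-M}$, with probability $1-o(1)$. By conditional independence, on average over $t$,
$$H(q^{[t+M]}\mid q^{[t]},\tilde\alpha,\mathcal F)\le dM\log2+O_K(1).$$
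Sum over $t$, divide by $M$, and let $M\to\infty$ after $n\to\infty$. This gives
$$H(q^{[T]}\mid\mathcal F)\le dT\log2+o(n).$$

On the other hand, $H(q^{[T]}\mid\mathcal F,w)\ge dT\log2-o(n)$. This is trivial if $d=0$. If $d=1$, condition further on $b_0,\dots,b_{n-1}$. Then the law of $x_n=q(0)$ is the image under $\Psi_n$ of normalized length on $U_n\cap W(\eta_n)$. This random measure has dimension one, and its distribution does not depend on $n$. So the bound follows from Fatou's lemma.

Subtracting the two bounds gives (4.1), a contradiction. The equality $\delta=d$ now follows from Lemma 2.5(ii). ∎

## 5 Measures of transversal dimension zero

Proposition 4.1 still allows $\nu$ to have dimension zero, or to be spread over an uncountable family of curves. In this section we exclude both possibilities. In each case we find an event of probability $e^{-o(n)}$ on which $Y_n$ can be guessed from a short list, contrary to Lemma 3.3.

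### 5.1 Points

**Proposition 5.1.** We have $d\ne0$.

*Proof.* Suppose that $\delta=d=0$. Put $I_x(T)=-\log\nu(D(x,e^{-T}))$, $C=k+1$ and $\varepsilon=c/(8C)$. By Egorov's theorem there is a set $E$ of positive measure on which the following hold uniformly.

- $I_x(T)\to\infty$, because $\nu$ is non-atomic, and $I_x(T)=o(T)$.
- Given $x_0=x$, the probability that both $\Omega_n$ and the inequality of Lemma 2.5(iii) hold at time $n$ tends to $1$.

Let $q(T)$ be the largest integer $q$ with $\nu\{x\in E:I_x(T)\ge q\}\ge1/q$. This function is non-decreasing, tends to infinity, and is $o(T)$. So there are arbitrarily large $T$ with $q(CT)\le2Cq(T)$. For such $T$ put
$$F=\{x\in E:I_x(T)\ge q(T),\ I_x(CT)<2q(CT)\},\qquad n=\lceil2q(CT)/\varepsilon\rceil .$$
Then $n$ is comparable to $q(T)$, we have $n=o(T)$, and
$$\nu(F)\ge\frac1{q(T)}-\frac1{2q(CT)}\ge\frac1{2q(T)} .$$

The set $E$ is covered by $e^{o(n)}$ discs of radius $e^{-2\lambda n}$. So one such disc $D$ satisfies $\nu(F\cap D)\ge e^{-o(n)}$. A disc of radius $e^{-T}$ centred in $F$ has mass at most $e^{-q(T)}$, which is exponentially small in $n$. Hence $F\cap D$ contains points $z_0,\dots,z_k$ at mutual distances at least $e^{-T}$.

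Put $r=e^{2\lambda n-CT}$ and $B=\{y:\nu(D(y,r))\ge e^{-2\varepsilon n}\}$. The set $B$ is covered by at most $e^{2\varepsilon n}$ discs of radius $2r$. By the choice of $E$ and $F$, all the points $w_n(z_l)$ lie in $B$ with probability $1-o(1)$. So the event
$$\Omega_n\cap\{x_0\in F\cap D\}\cap\{w_n(z_0),\dots,w_n(z_k)\in B\}$$
has probability at least $e^{-o(n)}$.

On this event, (2.3) and Cauchy's formula for divided differences give
$$Y_n=\frac{w_n[z_0,\dots,z_k]}{w_n[z_0,z_1]^k}+O(e^{-\lambda n/2}).$$
Moving the values $w_n(z_l)$ by at most $2r$ changes this quotient by at most $re^{kT+O(n)}=e^{-T+O(n)}$. This is negligible, since $n=o(T)$. Thus $Y_n$ lies in one of at most $e^{2C\varepsilon n}=e^{cn/4}$ fixed discs of radius $e^{-\lambda n/4}$. By Lemma 3.3 the event has probability at most $e^{-3cn/4}$, a contradiction. ∎

### 5.2 Curves

**Proposition 5.2.** If $d=1$, then some real analytic arc has positive $\nu$-measure.

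*Proof.* Suppose not. We shall recover $Y_n$ from the images of two nearby arcs. Let $K$ be a large integer depending only on $k$, and let $\varepsilon>0$ be small in terms of $K$.

*Step 1: two nearby arcs.* Choose $B$ with $\nu(B)>1-\varepsilon$ such that $\nu(D(y,r))=r^{1+o(1)}$ uniformly for $y\in B$. Let $n$ be uniform among the integers in $(N,2N]$. By the ergodic theorem and Egorov's theorem there is a set $E_0$ of positive measure such that, for all large $N$,
$$\mathbb P(\Omega_n\cap\{x_n\in B\}\mid x_0=x)>1-2\varepsilon\qquad(x\in E_0).\tag{5.1}$$
By the density theorem there is a set $E\subset E_0$ of positive measure such that $\nu(E_0\cap D(x,r))=r^{1+o(1)}$ uniformly for $x\in E$.

By Proposition 4.1, $\nu$ is an average of measures that are absolutely continuous with respect to length on analytic curves. Each arc is $\nu$-null. Hence $E$ meets in positive length uncountably many arcs, no two of which have a common subarc.

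By Lebesgue's density theorem, after one similarity of the plane, uncountably many of these arcs contain a graph $\{s+ig(s):|s|\le1\}$ of the following kind. The function $g$ is real on the real axis, it is holomorphic with $|g|<10^{-3}$ on $D(0,10)$, and $s+ig(s)\in E$ outside a set of $s$ of length less than $\varepsilon$. The similarity affects only constants. By separability we can choose two distinct such graphs $\gamma_1,\gamma_2$ whose functions are arbitrarily close on $D(0,9)$.

Let $\sigma_1,\sigma_2$ be the Schwarz reflections in these curves, and put $v=\sigma_2\circ\sigma_1-\mathrm{id}$. This is a non-zero holomorphic function with $|v|\le1$ on $D(0,4)$. Write $\sup_{D(0,2)}|v|=e^{-t}$. Then $t$ can be made arbitrarily large, and the two graphs are $O(e^{-t})$-close. Put
$$\rho=e^{-t/2},\qquad N=\lfloor t/(8\lambda)\rfloor .$$

*Step 2: a set of initial points.* By the Poisson–Jensen formula, $v$ has $O(t)$ zeros in $D(0,3)$, and $\int_{\gamma_1}|\log|v||=O(t)$. Also $|v'/v|=O(t^3)$ at the points of $D(0,2)$ whose distance from the zeros is at least $t^{-2}/2$.

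Divide $[-1,1]$ into intervals of length $\rho$. At least half of them have the following two properties, for an absolute constant $C_1$: the part of $\gamma_1$ over the interval is at distance at least $t^{-2}$ from the zeros, and $|v|\ge e^{-C_1t}$ at some point of it. By Markov's inequality, at least a quarter of the intervals have a third property as well: over the interval enlarged $100$ times, both graphs lie in $E$ up to a proportion $O(\varepsilon)$.

Let $X$ be the set of points of $E_0$ within distance $\rho$ of the parts of $\gamma_1$ over these intervals. By the choice of $E$, we have $\nu(X)\ge e^{-o(t)}$.

*Step 3: a short list.* Suppose that $x_0\in X$ and that $\Omega_n$ holds. By (2.3), $w_n$ is univalent with derivative $a_{0,n}(1+o(1))$ on a disc $D(x_0,r_0)$, where $r_0=e^{-\lambda n-o(n)}\gg\rho$. So near $x_n$ the images $\hat\gamma_1,\hat\gamma_2$ of the two curves are graphs over a common coordinate axis. Their functions $\hat g_1,\hat g_2$ are holomorphic on a disc of radius $e^{-o(t)}$, with derivatives within $o(1)$ of a real constant in $[-1,1]$.

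Let $r$ be the power of $2$ with $r\le|a_{0,n}|\rho<2r$. Then $e^{-t/2}\le r\le e^{-t/4+o(t)}$. Take independent variables $u_1,\dots,u_K$, with $u_l$ uniform in $[l/K,(l+\frac12)/K]$. Let $L_l$ be the chord of $D(x_n,20r)$ perpendicular to the axis at signed distance $ru_l$ from $x_n$.

The preimage of the point $L_l\cap\hat\gamma_i$ lies over the enlarged interval. Its law has density $O(K)$ with respect to normalized length there. By (5.1) and Fubini's theorem, given $x_0\in X$, the following holds with probability $1-O(K^2\varepsilon)$:

(a) $\Omega_n$ holds, and $x_n$ and all the $2K$ points $L_l\cap\hat\gamma_i$ lie in $B$.

If $x_n\in B$, then $B\cap D(x_n,20r)$ meets at most $re^{Kt+o(t)}$ squares of a grid of mesh $e^{-Kt}$. Each square meets $L_l$ with probability $O(Ke^{-Kt}/r)$. So outside an event of probability $o(1)$ we also have:

(b) each $L_l$ meets at most $e^{o(t)}$ of these squares.

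We can therefore fix $n$ and $u_1,\dots,u_K$ so that the event on which $x_0\in X$, (a) and (b) hold has probability at least $e^{-o(t)}$. On this event consider the following data: the axis, the number $r$, and the squares containing the $2K$ intersection points. They belong to a list of $e^{o(t)}$ possibilities which depends only on $x_n$.

*Step 4: recovering $Y_n$.* It remains to show that $x_n$ and these data determine $Y_n$ within $e^{-\lambda n/4}$. Indeed, Lemma 3.3 then bounds the probability of the event by $e^{o(t)-cn}$. Since $n\ge t/(8\lambda)$, this is a contradiction.

Lagrange interpolation at the $K$ nodes determines $\hat g_1$ and $\hat g_2$ on a disc of radius $100r$, with error
$$O\big((re^{o(t)})^K+e^{-Kt}\big)=O(e^{-Kt/5}).$$
So the reflections $\hat\sigma_i$ in $\hat\gamma_i$, and the function $\hat v=\hat\sigma_2\circ\hat\sigma_1-\mathrm{id}$, are determined on $D(x_n,r)$ with error $O(e^{-Kt/5})$.

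Reflections are conformally natural, so $\hat v(w_n(z))=w_n(z+v(z))-w_n(z)$. On $D(x_0,r_0/2)$ we have $v=v(x_0)(1+O(t^3r_0))$ and $|v|/r_0\le e^{-2\lambda n}$. Together with (2.3), this gives
$$\frac{\hat v(x_n)}{\hat v}=(\Psi_n^{-1})'\,\big(1+O(e^{-\lambda n+o(n)})\big)\qquad\text{on }D(x_n,e^{-o(n)}).\tag{5.2}$$

We also have $|\hat v(x_n)|\ge e^{-C_1t}$. Hence the data determine the $k$-jet of $\hat v/\hat v(x_n)$ at $x_n$ within $e^{-Kt/5+(C_1+k)t}$. This is at most $e^{-t}$ if $K$ is large. By (5.2) and Cauchy's estimates, the data determine the $k$-jet of $\Psi_n^{-1}$, and hence $Y_n$, within $e^{-\lambda n+o(n)}$. ∎

## 6 Algebraicity of the invariant curves

In this section we assume that $d=1$. We write $\bar f(z)=\overline{f(\bar z)}$.

**Proposition 6.1.** The measure $\nu$ is carried by a real algebraic curve, and it is absolutely continuous with respect to length.

*Proof.* Absolute continuity follows from Proposition 4.1. By Proposition 5.2 and ergodicity, $\nu$ is carried by the images under $G$ of one analytic arc. Outside a countable set, each point $x$ of their union lies on exactly one germ $\gamma_x$ of these curves, and this germ is regular.

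*Step 1: complexification.* The set $\{(z,\bar z):z\in\gamma_x\}$ lies in a unique germ of complex curve in $\widehat{\mathbb C}^2$. Let $S(x)$ be the Riemann surface of its complete analytic continuation, that is, its connected component in the space of irreducible germs of curves. Let $A,B:S(x)\to\widehat{\mathbb C}$ be the two coordinates. An antiholomorphic involution of $S(x)$ exchanges $A$ and $\overline B$.

A non-constant holomorphic map from a connected Riemann surface to $\widehat{\mathbb C}^2$ lifts to $S(x)$ as soon as one of its germs does. In particular $h\times\bar h$ maps each such surface $S$ to another one, denoted by $hS$. The fibres of this map have at most $(\deg h)^2$ points.

Thus $S(x_n)$ is a stationary Markov chain on a countable set. Let $\mathcal S$ be its set of states of positive probability. All of them are recurrent. Fix $S\in\mathcal S$ and put $G_S=\{h\in G:hS=S\}$. By recurrence, for each $g\in G$ there is $u\in G$ with $u\circ g\in G_S$.

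Given $\mathcal P_0$, the point $x_0$ has a non-atomic law on the curve $\Psi_0(W)$. So almost surely the germ of this curve at $\xi=0$ is $\gamma_{x_0}$. Complexifying its parametrization gives a non-constant holomorphic map $\mathbb C\to S$. Hence $S$ is $\mathbb C$, or $\mathbb C^*$, or compact of genus at most one.

*Step 2: there is no invariant affine structure.* Suppose that we could measurably choose holomorphic charts $\chi_x$, at almost all points with $S(x)=S$, in which all elements of $G_S$ are affine. At the visits to $S$, put $F_n=\chi_{x_n}\circ\Psi_n$. Then
$$a_{0,n}\frac{F_n''}{F_n'}(a_{0,n}\xi)=\frac{F_0''}{F_0'}(\xi).$$
So each Taylor coefficient of $F_n''/F_n'$ tends to $0$ along these visits. By Poincaré recurrence it vanishes. Then $F_0$ is affine, and $\Psi_0$ is determined by $x_0$ when $S(x_0)=S$. This contradicts Lemma 3.3(i).

*Step 3: $S$ is compact.* Suppose not. Each $h\in G_S$ induces a self-map $P_h$ of $S$ with finite fibres. It is a polynomial if $S=\mathbb C$ and a monomial if $S=\mathbb C^*$. By Step 2 these maps cannot all lift to affine maps of the universal cover. So $S=\mathbb C$, and $\deg P_{h_0}\ge2$ for some $h_0\in G_S$.

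By Lemma 2.3(i) and Step 2, the maps $h_0^n\circ g$ with $n\ge1$ and $g\in G_S$ cannot all be exceptional. Hence there is a non-exceptional $h\in G_S$ with $\deg P_h\ge2$.

We have $A\circ P_h=h\circ A$. So near infinity, $A^*\mu_h$ is invariant under the deck transformations of all iterates of $P_h$. In the Böttcher coordinate, these include arbitrarily small rotations. The function $A$ is transcendental, since otherwise $B$ would be rational too and the continuation would be compact. By Picard's theorem, the support of $A^*\mu_h$ contains non-critical points of $A$ arbitrarily close to infinity. At such a point, the small rotations give infinitely many symmetries of $\mu_h$ converging to the identity. This contradicts Theorem 2.2.

So every $S\in\mathcal S$ is the normalization of an algebraic curve. The corresponding germs $\gamma_x$ lie in the real algebraic curve that it defines.

*Step 4: $\mathcal S$ is finite.* Fix a non-exceptional $f\in G$, and let $S\in\mathcal S$. The maps $A$ and $B$ have the same degree $b$, so $A^*\omega-B^*\omega=dd^c\phi$ with $\phi$ bounded. Pull this identity back by $P_h$, where $h=u\circ f^L\in G_S$. Divide by $\deg h$ and let $L\to\infty$. By (2.1),
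$$A^*\mu_f=B^*\mu_{\bar f}.$$

Fix five disjoint discs meeting $J(f)$, independently of $S$. By the Riemann–Hurwitz formula, the total ramification of $A$ is at most $2b$. Over one of the discs it is at most $2b/5$. There the ramified components account for at most $4b/5$ sheets, so $A$ has a univalent inverse branch. The map $\sigma=B\circ A^{-1}$ satisfies $\sigma^*\mu_{\bar f}=\mu_f$, and it determines $S$.

Since $\mu_{\bar f}$ has continuous potentials, the maps with $\sigma^*\mu_{\bar f}=\mu_f$ on a fixed disc meeting $J(f)$ form a normal family without constant limits [DFG, Lemma 2.3]. If the family were infinite, we could compose a convergent sequence of distinct members with a local inverse of its limit. This would contradict Theorem 2.2. ∎

## 7 Proofs of the main results

In this section we treat atoms, assemble the i.i.d. theorem, and return to Markov systems.

**Lemma 7.1.** Let $\tau$ be a probability measure on $G_0$. An ergodic stationary measure with an atom has finite support.

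*Proof.* The set of atoms is forward invariant, so it has full measure. On it the Markov chain is irreducible and recurrent. Hence the atoms and the generators of $G_0$ are all defined over one finitely generated field $\mathbb K$.

By [Mo] there is a height function $\mathrm{ht}\ge0$ on $\mathbb P^1(\mathbb K)$ whose sublevel sets are finite, and which satisfies $\mathrm{ht}\circ f=(\deg f)\,\mathrm{ht}+O(1)$ for each rational map $f$ over $\mathbb K$. So $\mathrm{ht}\circ f\ge2\,\mathrm{ht}-C$ for the finitely many generators. A point of height larger than $C$ never returns to itself. Thus all atoms have height at most $C$. ∎

**Theorem 7.2.** Let $\tau$ be as in Setting 2.1. Every ergodic stationary measure $\nu$ with positive exponent is finitely supported, or absolutely continuous on a real algebraic curve, or equivalent to area.

*Proof.* By Lemma 7.1 we may assume that $\nu$ is non-atomic. Then $d\neq0$ by Proposition 5.1. The case $d=1$ is Proposition 6.1.

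If $d=2$, then $\eta_0$ is Lebesgue measure, so $\nu=\mathbb E\,\nu^{\mathcal P}$ is absolutely continuous. Conversely, let $\nu(X)=0$. Almost surely $\Psi_0(\xi)\notin X$ for $\eta_0$-almost every $\xi$. Since $\Psi_0$ omits at most two values, $X$ has zero area. ∎

*Proof of Main Result 1.* Take $i$ as in Definition 1.1. Let $\tau_i$ be the law of the composition along an excursion from $i$ to $i$. The excursion has finite mean length, and the atoms of $\tau_i$ generate $H_i^i$. By inducing, the normalization of $\nu_i$ is $\tau_i$-stationary and ergodic, with exponent $\lambda(\nu)/\nu_i(\widehat{\mathbb C})>0$. So Theorem 7.2 applies to it.

Every other $\nu_j$ is a countable weighted sum of images of $\nu_i$ under elements of $H_i^j$. Also $h_*\nu_j\ll\nu_i$ for $h\in H_j^i$. Hence $\nu_j$ is of the same type as $\nu_i$.

In the second case, let $C_j$ be the real Zariski closure of $\operatorname{supp}\nu_j$. For $f\in\operatorname{supp}\tau_{jl}$ we have $f(\operatorname{supp}\nu_j)\subset\operatorname{supp}\nu_l$, and therefore $f(C_j)\subset C_l$. ∎

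*Proof of Main Result 2.* The measure $\nu$ is stationary and ergodic for $\tau=\frac12(\delta_f+\delta_g)$. By Lemma 7.1 we may assume that it is non-atomic.

Invariant measures on the Julia set of a rational map have non-negative exponent [Pr]. Non-atomic invariant measures on the Fatou set live on rotation domains and have exponent zero. So $\int\log\|Dg\|\,d\nu\ge0$. Hence $\lambda(\nu)>0$, and Main Result 1 applies.

If $f$ is hyperbolic, a non-atomic $f$-invariant measure lives on $J(f)$, so its exponent for $f$ is positive. ∎

*Proof of Main Result 3.* A neighbourhood of $\infty$ is uniformly superattracted to $\infty$. So an ergodic stationary measure with positive exponent has bounded support in $\mathbb C$. This excludes the third case of Main Result 1, and the hypothesis excludes the other two. By ergodic decomposition, $\lambda(\nu)\le0$ for every stationary $\nu$.

Let $\lambda_\varepsilon$ be the maximum, over stationary measures, of the mean of the continuous function $\log(\|Df\|+\varepsilon)$. By compactness, $\lambda_\varepsilon$ decreases to $\lambda_*=\max_\nu\lambda(\nu)$ as $\varepsilon\to0$. By Breiman's law of large numbers, for each initial state, almost surely all limits of the empirical measures are stationary. So the upper average of $\log(\|Df\|+\varepsilon)$ along the orbit is almost surely at most $\lambda_\varepsilon$. This proves the assertion on upper exponents.

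If no ergodic stationary measure has exponent $0$, then $\lambda_*<0$, and so $\lambda_\varepsilon<0$ for some $\varepsilon$. On discs of a fixed small radius, each generator has Lipschitz constant at most $\|Df\|+\varepsilon$, evaluated at the centre. Hence for each $(z,i)$, almost surely the images of some neighbourhood of $z$ have diameters tending to $0$. The indicator of tending to infinity is then almost surely constant near $z$. By dominated convergence, $\mathbb T_{\infty,\tau}$ is continuous at $(z,i)$. ∎

**Example 7.3.** Let $f$ be the Lattès map induced by multiplication by $5$ on the square torus, normalized to have postcritical set $\{\pm1,\pm i\}$. Let $g$ be its conjugate by a rotation of the octahedron $P=\{0,\infty,\pm1,\pm i\}$, with postcritical set $\{0,\infty,\pm1\}$. The densities of $\mu_f$ and $\mu_g$ have different poles, so $\frac12(\delta_f+\delta_g)$ is non-degenerate.

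Both maps are real and fix $P$ pointwise. Their critical points are simple, lie outside $P$, and map into $P$. So both maps uniformly expand the hyperbolic metric of the orbifold with weight $2$ at each point of $P$. The usual bounded distortion argument gives a stationary measure with a density on the sphere, and another with a density on $\mathbb R\cup\{\infty\}$. Together with the point masses on $P$, these realize all three cases of Main Result 1 in a single system.
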